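\documentclass[]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\gr}{\operatorname{gr}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Embedding dimension and immersion dimension]{A bound for the embedding dimension of a manifold in terms of its immersion dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $n$-manifold which immerses in $\R^{2n-100(j+1)^2}$ is shown to embed in $\R^{2n-j}$. No connectivity is assumed, and the same holds for finite polyhedra. It follows that every closed $n$-manifold embeds in dimension $2n+1-\lfloor\sqrt{\alpha(n)}/10\rfloor$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$, and that every closed immersed hypersurface of $\R^{n+1}$ embeds in dimension $2n+1-\lfloor\sqrt{n-1}/10\rfloor$. Both bounds improve Whitney's embedding theorem by an unbounded amount. The main step is a quantitative vanishing theorem, related to Lin's theorem, for the bordism class of the double points of an immersion.
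\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}
A generic map from a closed $n$-manifold into Euclidean space can fail to be an embedding in two ways: it can have singularities, and it can have self intersections. The first defect is local and is accessible to the theory of Smale and Hirsch \cite{Hir}. If $\alpha(n)$ denotes the number of ones in the binary expansion of $n$, then by a theorem of Cohen \cite{Coh} every closed $n$-manifold, $n>1$, immerses in $\R^{2n-\alpha(n)}$. In some dimensions the singular maps have been classified as well, up to homotopies that preserve the singularity types and ignore self intersections. This was done by Juh\'asz \cite{Juh} for maps into $\R^{2n-1}$ and by Andersson \cite{And} for maps $S^3\to\R^4$. Here we take up the second defect, and ask how many additional dimensions are needed to get rid of the self intersections once the singularities are gone.

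Whitney \cite{Whi} embedded every closed $n$-manifold in $\R^{2n}$. By work of Haefliger and Hirsch \cite{HaHi2} and Massey \cite{Mas}, $\R^{2n-1}$ suffices when $n>4$ is not a power of two. The \emph{embedding conjecture} asserts that $\R^{2n-\alpha(n)+1}$ always suffices, see \cite{Sko}. This would be optimal, and Brown \cite{Bro} proved it up to cobordism. A second conjecture, attributed to Hirsch, predicts that parallelizable $n$-manifolds, all of which immerse in $\R^{n+1}$, embed in dimension about $3n/2$. The classical theorems that give embeddings in $\R^{2n-j}$ for large $j$ require the connectivity of the manifold to grow with $j$, see \cite{HaHi2} and, in the stably parallelizable case, De Sapio \cite{DeS}. To our knowledge no bound $2n-j$ with $j$ unbounded was known in either conjecture, along any sequence of dimensions.

Our main result converts immersions into embeddings with no assumption on connectivity. Embeddings of manifolds are understood to be smooth, and embeddings of simplicial complexes to be piecewise linear.

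\begin{theorem}
\label{main}
Let $X$ be a closed smooth $n$-manifold or a finite $n$-dimensional simplicial complex, and let $j\ge0$ be an integer. If there is a locally injective continuous map $X\to\R^{2n-100(j+1)^2}$, then $X$ embeds in $\R^{2n-j}$.
\end{theorem}

\begin{theorem}
\label{bounds}
Let $M$ be a closed smooth $n$-manifold, $n>1$.
\begin{enumerate}
\item[(a)] $M$ embeds in $\R^m$ for $m=2n+1-\lfloor\frac1{10}\sqrt{\alpha(n)}\rfloor$.
\item[(b)] If $M$ immerses in $\R^{n+1}$, in particular if $M$ is stably parallelizable, then $M$ embeds in $\R^m$ for $m=2n+1-\lfloor\frac1{10}\sqrt{n-1}\rfloor$.
\item[(c)] The embedding conjecture holds for $M$ if $M$ immerses in $\R^{2n-100\alpha(n)^2}$. In particular it holds for all stably parallelizable manifolds of dimension $n>19600$.
\end{enumerate}
\end{theorem}

Let $e(n)$ be the least dimension in which all closed $n$-manifolds embed. A product of $\alpha(n)$ projective spaces $\R P^{2^i}$ shows that $e(n)\ge 2n-\alpha(n)+1$. Hence, by (a), $2n-e(n)$ tends to infinity along a sequence of dimensions if and only if $\alpha(n)$ does. For each fixed $j$, the dimensions $n$ in which all closed manifolds embed in $\R^{2n-j}$ have density one. We do not prove either conjecture in full. They predict savings of order $\alpha(n)$ and $n$, and we obtain savings of order $\sqrt{\alpha(n)}$ and $\sqrt n$.

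One may also ask which regular homotopy classes contain embeddings, a question studied for spheres in codimension two in \cite{HuMe} and \cite{EkSz}. If $n$ is not close to a multiple of a large power of two, the embedding can be found in the class of the given immersion.

\begin{theorem}
\label{regular}
Let $M$ be a closed smooth $n$-manifold, let $j\ge0$, and let $P$ be a power of two that divides none of the integers $n-2j,\dots,n+6j+4$. If $J>(6j+4)P+j$, then every immersion $M\to\R^{2n-J}\subset\R^{2n-j}$ is regularly homotopic in $\R^{2n-j}$ to an embedding.
\end{theorem}

Some condition on $n$ is needed here, see the remark at the end of Section \ref{proofs}.

The double points of an immersion define a bordism class, as in Dax \cite{Dax} and Hatcher and Quinn \cite{HaQu}, which can be viewed as a Hopf invariant \cite{CrRa}. It lies in a homotopy group of the quadratic construction on a spectrum, and each additional target dimension multiplies it by an Euler class $a$. The inverse limit of the resulting system of spectra is described by Lin's theorem \cite{Lin} and its extensions \cite{LuRo,NiSc}. We need instead an explicit power of $a$ that kills the class, uniformly in the spectrum. Such a power is provided, under a congruence condition, by Proposition \ref{vanishing}. The computational input is due to Hahn and Wilson \cite{HaWi}, who treated the Eilenberg--Mac Lane spectrum $H\F$ by descent, and the reduction of the qualitative statement to $H\F$ appears in \cite{NiSc}. What we add is a way of combining the two at quadratic cost, and the observation that the congruence condition only has to hold for a skeleton of $X$.

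Section \ref{background} collects background material. In Section \ref{invariants} we define the two invariants, the Euler class and the double point class, and carry out the reduction to a skeleton. Section \ref{descent} recalls the calculation of Hahn and Wilson, and Section \ref{vanishingsection} proves the vanishing theorem. The three theorems are deduced in Section \ref{proofs}.

\section{Deleted products and spectra with involution}
\label{background}
Subsection \ref{deleted} states the embedding criteria that we use. Subsections \ref{spectra} and \ref{towers} set up notation and prove three formal lemmas. We write $C_2$ for the group of order two and $\sigma$ for its sign representation.

\subsection{Deleted products}
\label{deleted}
Let $X$ be as in Theorem \ref{main}, and let $\Delta\subset X\times X$ be the diagonal. The group $C_2$ acts freely on the \emph{deleted product} $\tilde X=X\times X\setminus\Delta$. An embedding $f\colon X\to\R^m$ determines the equivariant map
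\[
\tilde f\colon\tilde X\to S^{m-1},\qquad \tilde f(x,y)=\frac{f(x)-f(y)}{|f(x)-f(y)|},
\]
where $S^{m-1}$ has the antipodal action.

\begin{theorem}
\label{criteria}
Assume that $2m\ge3(n+1)$.
\begin{enumerate}
\item[(i)] \emph{(Haefliger \cite{Hae}, Weber \cite{Web}.)} Every equivariant map $\tilde X\to S^{m-1}$ is equivariantly homotopic to $\tilde f$ for some embedding $f\colon X\to\R^m$.
\item[(ii)] \emph{(Haefliger and Hirsch \cite{HaHi1}.)} Two immersions of a closed $n$-manifold $M$ in $\R^m$ are regularly homotopic if their normalized differentials, as maps from the unit tangent bundle of $M$ to $S^{m-1}$, are equivariantly homotopic.
\end{enumerate}
\end{theorem}

\subsection{Spectra with involution}
\label{spectra}
By a \emph{$C_2$-spectrum} we mean a spectrum with an action of $C_2$, that is, an object of the symmetric monoidal $\infty$-category $\operatorname{Fun}(BC_2,\mathrm{Sp})$. Ordinary spectra are given the trivial action. Limits, colimits, and quotients are homotopy invariant ones, and \emph{ring} means commutative algebra in the sense of \cite{Lur}. A $C_2$-spectrum is \emph{$c$-connective} if its underlying homotopy groups vanish in degrees less than $c$, and \emph{induced} if it has the form $C_{2+}\wedge Z$. We write $\Sph$ for the sphere spectrum, $D$ for Spanier--Whitehead duality, and $H=H\F$.

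For a $C_2$-spectrum $W$ and integers $n,k$ put
\[
\pi_{n,k}W=\pi_n\big((W\wedge S^{k\sigma})_{hC_2}\big),\qquad
\pi^h_{n,k}W=\pi_n\big((W\wedge S^{k\sigma})^{hC_2}\big).
\]
The inclusion $a\colon S^0\to S^\sigma$ acts on both, with bidegree $(0,1)$.

For a spectrum $Y$ let $NY$ be $Y\wedge Y$ with the involution that exchanges the factors. The functor $N$ is symmetric monoidal, and for a ring spectrum $B$ the multiplication is an equivariant ring map $NB\to B$. We have
\begin{equation}
\label{shift}
N(\Sigma^iY)=S^{i+i\sigma}\wedge NY,\qquad
\pi_{n,k}(S^{b+c\sigma}\wedge W)=\pi_{n-b,k+c}W.
\end{equation}

\begin{lemma}
\label{basic}
Let $W$ be a $C_2$-spectrum.
\begin{enumerate}
\item[(i)] If $W$ is $c$-connective, then $\pi_{n,k}W=0$ for $n-k<c$.
\item[(ii)] If $W$ is induced, then $a$ acts as zero on $\pi_{*,*}W$ and on $\pi^h_{*,*}W$.
\item[(iii)] There is a natural $a$-linear exact sequence
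\[
\cdots\to\pi_{n,k}W\xrightarrow{\operatorname{tr}}\pi^h_{n,k}W\to(a^{-1}\pi^h_{*,*}W)_{n,k}\to\pi_{n-1,k}W\to\cdots.
\]
The transfer $\operatorname{tr}$ is an isomorphism if $W$ has a finite filtration with induced quotients.
\end{enumerate}
\end{lemma}

\begin{proof}
Homotopy orbits preserve connectivity, which gives (i). The map $C_{2+}\wedge a$ is null because $a$ is nonequivariantly null, which gives (ii). For (iii), smash $W\wedge S^{k\sigma}$ with the cofiber sequence $S(e\sigma)_+\to S^0\to S^{e\sigma}$ and take homotopy fixed points. On the first term these agree with homotopy orbits, since the unit sphere $S(e\sigma)$ is a finite free complex. Now let $e$ tend to infinity. The last assertion follows from (ii).
\end{proof}

\subsection{Towers}
\label{towers}
Let $W^\bullet$ be a tower $W^0\leftarrow W^1\leftarrow\cdots$ of $C_2$-spectra. Put $\gr^w=W^w/W^{w+1}$ and $\gr^{-1}=0$. We denote by $E^w_{n,k}(W^\bullet)$ the homology of
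\[
\pi_{n+1,k}\gr^{w-1}\to\pi_{n,k}\gr^{w}\to\pi_{n-1,k}\gr^{w+1}.
\]
This is the second page of the spectral sequence of the tower. No convergence statement will be needed.

\begin{lemma}
\label{push}Suppose that $a^P$ annihilates $E^w_{n,*}(W^\bullet)$ for all $w<w_0$. Then for each $z\in\pi_{n,*}W^0$ the class $a^{w_0P}z$ lifts to $\pi_{n,*}W^{w_0}$.
\end{lemma}

\begin{proof}
Suppose that $a^{wP}z$ has a lift $z_w\in\pi_{n,*}W^w$, where $w<w_0$. The image of $z_w$ in $\pi_{n,*}\gr^w$ is a cycle. Hence the image of $a^Pz_w$ is the boundary of some $y\in\pi_{n+1,*}\gr^{w-1}$. Let $y'\in\pi_{n,*}W^w$ be the image of $y$ under the connecting homomorphism. Then $y'$ maps to zero in $\pi_{n,*}W^0$, and $a^Pz_w-y'$ lifts to $W^{w+1}$.
\end{proof}

Next let $W^{p,s,l}$, $(p,s,l)\in\N^3$, be a diagram of $C_2$-spectra whose maps decrease the indices. Taking quotients in the first two variables gives, for each $(p,s)$, a tower $G_{p,s}^\bullet$ in the variable $l$.

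\begin{lemma}
\label{total}
Let $U^w=\colim_{2p+2s+l\ge w}W^{p,s,l}$. Then $U^0=W^{0,0,0}$, and there are $a$-linear isomorphisms
\[
E^w_{n,*}(U^\bullet)\cong\bigoplus_{2p+2s+l=w}E^l_{n,*}(G^\bullet_{p,s}).
\]
\end{lemma}

\begin{proof}
For an upward closed set $\Theta\subset\N^3$ let $W(\Theta)$ be the colimit over $\Theta$. Then $W(\Theta\cup\Theta')$ is the pushout of $W(\Theta)$ and $W(\Theta')$ under $W(\Theta\cap\Theta')$. Hence, for $\Theta'\subset\Theta$, the quotient $W(\Theta)/W(\Theta')$ depends only on $\Theta\setminus\Theta'$, and it splits when this set is a union of mutually incomparable subsets. Two distinct points with $2p+2s+l\in\{w,w+1\}$ are comparable only if they have the same $p$ and $s$. Therefore $U^w/U^{w+1}$ is the sum of the spectra $\gr^lG^\bullet_{p,s}$ with $2p+2s+l=w$, and the connecting map to $\Sigma\,U^{w+1}/U^{w+2}$ is the sum of the connecting maps of the towers $G^\bullet_{p,s}$.
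\end{proof}

Finally let $R\to R'$ be a map of $C_2$-rings with fiber $I$. Its \emph{Adams tower} $I^{\otimes\bullet}$ consists of the tensor powers of $I$ over $R$. The second page is the cohomology of the Amitsur complex, see \cite[Section 2]{MNN}:
\begin{equation}
\label{amitsur}
E^l_{n,k}(I^{\otimes\bullet})=H^l\big(\pi_{n+l,k}\,R'^{\,\otimes_R(\bullet+1)}\big).
\end{equation}
Any two maps between two given $R$-algebras induce homotopic cosimplicial maps. So if there are $R$-algebra maps both ways between $R'$ and $R''$, then the groups \eqref{amitsur} for $R'$ and $R''$ are $a$-linearly isomorphic.

\section{The invariants}
\label{invariants}
In this section $X$ is a finite $n$-dimensional simplicial complex, for instance a triangulated manifold. Subsections \ref{euler} and \ref{double} define the obstruction to embedding $X$ and the double point class of a locally injective map. Subsection \ref{skeleton} shows that the first vanishes if the second vanishes on a skeleton.

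\subsection{The Euler class}
\label{euler}
For a pair $(V,V')$ of $C_2$-spaces let $\omega^m(V,V')$ be the group of homotopy classes of maps of $C_2$-spectra $\Sigma^\infty V_+/\Sigma^\infty V'_+\to S^{m\sigma}$. These groups have the usual cup products, and $a^m\in\omega^m(V)$ is the stable cohomotopy Euler class of $m\sigma$.

Let $g\colon V\to m\sigma$ be an equivariant map with no zeros on $V'$. Regarded as a map of pairs into $(m\sigma,m\sigma\setminus0)$, it defines a class $\gamma(g)\in\omega^m(V,V')$. The homotopy $tg$ shows that the image of $\gamma(g)$ in $\omega^m(V)$ is $a^m$. In particular $a^m$ vanishes on $V'$. Composing $g$ with the inclusion $m\sigma\subset(m+1)\sigma$ multiplies $\gamma(g)$ by $a$. The next lemma is standard, see \cite[Part II, Section 4]{CrJa}.

\begin{lemma}
\label{section}
Let $(V,V')$ be a finite free $C_2$-CW pair of dimension at most $2m-3$. If $\gamma(g)=0$, then $g|_{V'}$ extends to an equivariant map $V\to m\sigma\setminus0$.
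\end{lemma}

\begin{proof}
Equivariant maps to $m\sigma\setminus0$ are sections of a bundle over $V/C_2$ with fiber $\R^m\setminus0$. Null homotopies of $a^m$ are sections of a bundle whose fiber is the space of paths from $0$ to $\infty$ in $\Omega^\infty\Sigma^\infty S^m$. Sending a vector to the ray through it maps the first bundle to the second, and this map is $(2m-3)$-connected on fibers by the Freudenthal theorem. The hypothesis says that the image of $g|_{V'}$ extends to a section of the second bundle. By obstruction theory that section lifts, relative to $V'$.
\end{proof}

\subsection{The double point class}
\label{double}
Let $f\colon X\to\R^{m}$ be locally injective, and put $g(x,y)=f(x)-f(y)$. By compactness, $g$ has no zeros on $O\setminus\Delta$ for a sufficiently small closed invariant regular neighborhood $O$ of $\Delta$. If $X$ is a smooth manifold we take $O$ to be a tubular neighborhood. Let $K$ be the closure of the complement of $O$, and let $K'=K\cap O$. Then $(K,K')$ is a finite free pair, and $K$ is an equivariant deformation retract of $\tilde X$. By Lemma \ref{basic}(iii),
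\[
\gamma(g|_K)\in\omega^m(K,K')=\pi^h_{0,m}D(K/K')\cong\pi_{0,m}D(K/K').
\]
Since $K/K'=(X\times X)/O$, there is a cofiber sequence
\begin{equation}
\label{cofiber}
D(K/K')\to N(DX_+)\to DO_+ .
\end{equation}

\begin{definition}
\label{defdelta}
The \emph{double point class} $\delta(f)\in\pi_{0,m}N(DX_+)$ is the image of $\gamma(g|_K)$ under the first map in \eqref{cofiber}.
\end{definition}

By construction, the class $\operatorname{tr}\delta(f)\in\omega^m(X\times X)$ restricts to $a^m$ on $K$. Hence
\begin{equation}
\label{restrict}
\operatorname{tr}\delta(f)|_{\tilde X}=a^m .
\end{equation}

\begin{remark}
For a self transverse immersion of a manifold, $\delta(f)$ corresponds under the Pontryagin--Thom construction to the normal bordism class of the double point manifold. We will not use this description.
\end{remark}

\subsection{Reduction to a skeleton}
\label{skeleton}
Let $X^{(d)}$ denote the $d$-skeleton of $X$, and let $\delta_d(f)\in\pi_{0,m}N(DX^{(d)}_+)$ be the restriction of $\delta(f)$.

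\begin{proposition}
\label{reduction}
Let $f\colon X\to\R^m$ be locally injective, let $1\le q\le n$, and let $m'\ge m$. If $a^{m'-m}\delta_{n-q}(f)=0$, then $a^{m'+2q}=0$ in $\omega^{m'+2q}(\tilde X)$.
\end{proposition}

\begin{proof}
Let $A$ be the subcomplex of the barycentric subdivision of $X$ spanned by the barycenters of the simplices of dimension greater than $n-q$. Then $\dim A\le q-1$, and $X\setminus A$ deformation retracts onto $X^{(n-q)}$. So $a^{m'-m}\operatorname{tr}\delta(f)$ vanishes on $(X\setminus A)\times(X\setminus A)$. By \eqref{restrict}, $a^{m'}$ vanishes on the open set
\[
V_0=\{(x,y)\in\tilde X: x\notin A,\ y\notin A\}.
\]

Embed $A$ in $\R^{2q-1}$ and extend the embedding to a continuous map $h_1\colon X\to\R^{2q-1}$. Let $h_2$ be the distance to $A$, and put $h=(h_1,h_2)\colon X\to\R^{2q}$. Then $a^{2q}$ vanishes on the open set
\[
V_1=\{(x,y)\in\tilde X:h(x)\ne h(y)\}.
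\]
Two distinct points of $A$ are separated by $h_1$, and a point of $A$ is separated from a point outside $A$ by $h_2$. Thus $\tilde X=V_0\cup V_1$. The classes $a^{m'}$ and $a^{2q}$ lift to the pairs $(\tilde X,V_0)$ and $(\tilde X,V_1)$ respectively, so their product is zero.
\end{proof}

\section{Descent}
\label{descent}
In this section we bound the $a$-torsion on the second page of the Adams tower of the multiplication $NH\to H$. The calculation is that of Hahn and Wilson, rewritten for homotopy orbits.

Let $C^l=H^{\otimes_{NH}(l+1)}$. We have $\pi^h_{*,*}H=\F[a,u^{\pm1}]$, where $u\in\pi^h_{1,1}H$ is the Thom class. Let $u_0,\dots,u_l\in\pi^h_{1,1}C^l$ be the images of $u$ under the inclusions of the $l+1$ factors. The underlying spectrum of $C^1$ is $\mathrm{THH}(\F)$, whose homotopy ring is polynomial on a class of degree $2$ by B\"okstedt's theorem.

\begin{theorem}[Hahn and Wilson \cite{HaWi}]
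\label{hahnwilson}
There is a class $x\in\pi^h_{1,-1}C^1$ such that $u_1=u_0+a^2x$ and such that the underlying class of $x$ is the polynomial generator of $\pi_*\mathrm{THH}(\F)$.
\end{theorem}

\begin{proposition}
\label{torsion}
Let $I$ be the fiber of $NH\to H$, and let $P$ be a power of two that does not divide $n+l+1$. Then $a^P$ annihilates $E^l_{n,*}(I^{\otimes\bullet})$.
\end{proposition}

\begin{proof}
The ring $C^l$ is the tensor product over $H$ of $l$ copies of $C^1$. Let $x_1,\dots,x_l$ be the corresponding copies of $x$, so that $u_i=u_{i-1}+a^2x_i$. By the K\"unneth theorem the monomials in the $x_i$ form a basis of $C^l$ as a module over the first factor $H$. Hence $\Lambda^l=\pi^h_{*,*}C^l$ is the $a$-adic completion of the bigraded ring $\F[a,u_0^{\pm1},x_1,\dots,x_l]$. This has no $a$-torsion. By Lemma \ref{basic}(iii) and \eqref{amitsur},
\begin{equation}
\label{page}
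E^l_{n,k}(I^{\otimes\bullet})=H^l(a^{-1}\Lambda^\bullet/\Lambda^\bullet)_{n+l+1,k}.
\end{equation}

The cosimplicial operators act on the $u_i$ through their indices, and this determines their action on the $x_i$. It follows that $\Lambda^\bullet/a$ is the tensor product of $\F[u^{\pm1}]$ with the cobar complex of the Hopf algebra $\F[x]$, with $x$ primitive. The dual of this Hopf algebra is exterior on the duals of the $x^{2^r}$. Thus
\begin{equation}
\label{moda}
H^*(\Lambda^\bullet/a)=\F[u^{\pm1}][y_0,y_1,y_2,\dots],
\end{equation}
where $y_r$ is represented by $x^{2^r}$. Each $x^{2^r}$ is a cocycle already in $\Lambda^1$. Using cup products we represent every monomial $\mu$ in the $y_r$ by a cocycle of $\Lambda^\bullet$, also denoted $\mu$.

Let $r\ge0$, let $b$ be an odd multiple of $2^r$, and let $\mu$ be a monomial in $y_r,y_{r+1},\dots$. Put $c=u^b\smile\mu$. The coboundary of $u^b$ is
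\[
(u_0+a^2x)^b-u_0^b=a^{2^{r+1}}\big(u_0^{b-2^r}x^{2^r}+\text{multiples of }a\big).
\]
So the coboundary of $c$ is $a^{2^{r+1}}c'$, where $c'$ is a cocycle whose reduction modulo $a$ represents $u^{b-2^r}y_r\mu$.

Every monomial $u^{b'}\mu'\ne1$ in \eqref{moda} is the reduction of exactly one of the elements $c$, $c'$. Indeed, let $v$ be the $2$-adic valuation of $b'$ and let $r'$ be the least index occurring in $\mu'$. One of these may be infinite. The monomial comes from an element $c$, with $r=v$, if $v\le r'$. It comes from an element $c'$, with $r=r'$, if $r'<v$.

Let $\Gamma$ be the complex of free $\F[a]$-modules with basis $1$ and all the $c$, $c'$. Then $\Gamma\to\Lambda^\bullet$ is a quasi-isomorphism modulo $a$, hence modulo every power of $a$. Passing to the colimit, we may replace $\Lambda^\bullet$ by $\Gamma$ in \eqref{page}. The generator $1$ contributes only in first degree $0$. A pair $c,c'$ contributes a copy of $\F[a]/a^{2^{r+1}}$ in the first degree of $c$. This degree is divisible by $2^r$, since $u$ and $x$ both have first degree $1$. So if $P$ does not divide $n+l+1$, only pairs with $2^{r+1}\le P$ contribute to \eqref{page}.
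\end{proof}

\section{Vanishing}
\label{vanishingsection}
The aim of this section is the following proposition.

\begin{proposition}
\label{vanishing}
Let $n$ and $j\ge0$ be integers, let $P$ be a power of two that divides none of the integers $n-2j,\dots,n+6j+4$, and let $L>(6j+4)P$. Then
\[
a^L\colon\pi_{n,n-j-L}(NY)\to\pi_{n,n-j}(NY)
\]
is zero for every $0$-connective spectrum $Y$.
\end{proposition}

We would like to apply Proposition \ref{torsion} to all Postnikov layers of $Y$ at once. This cannot be done directly, since the layers need not be $H$-modules and the maps between them need not be $H$-linear. We therefore first replace $Y$ by a finite diagram of modules over $H$-algebras.

Fix $j$ and $Y$, and let $\mathcal T$ be the poset of nonempty subsets of $\{0,\dots,j\}$. For $T\in\mathcal T$ put
\[
B_T=H^{\wedge T},\qquad Y_T=B_T\wedge Y,\qquad\text{and let}\qquad U=\lim_{T\in\mathcal T}NY_T .
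\]
The units of the rings $B_T$ give a map $NY\to U$.

\begin{lemma}
\label{detect}
If $z\in\pi_{n,n-j-1}(NY)$ maps to zero in $\pi_{n,n-j-1}U$, then $az=0$.
\end{lemma}

\begin{proof}
Let $\bar H$ and $\bar N$ be the fibers of $\Sph\to H$ and $\Sph\to NH$. The cube $T\mapsto NB_T=(NH)^{\wedge T}$, with the empty set included, has total fiber $\bar N^{\wedge(j+1)}$. Hence $U=NY\wedge(\Sph/\bar N^{\wedge(j+1)})$. We claim that the composite
\begin{equation}
\label{null}
\bar N^{\wedge(j+1)}\to\Sph\xrightarrow{a}S^\sigma\wedge\tau_{\le j}\Sph
\end{equation}
is null. The map $\bar N\to\Sph$ factors through $\bar H$, which has the trivial action. So it is enough to show that every map from $\Sph$ to $Z=(S^\sigma\wedge\tau_{\le j}\Sph)^{hC_2}$ vanishes on $\bar H^{\wedge(j+1)}$.

The Postnikov filtration of $\tau_{\le j}\Sph$ gives a filtration $0=Z_{j+1}\to\cdots\to Z_0=Z$. The quotient $Z_i/Z_{i+1}$ is an $H\Z$-module. Its homotopy groups are the cohomology groups of $C_2$ with coefficients in $\pi_i\Sph$ twisted by the sign, and all of these, including $H^0$, are annihilated by $2$. Thus $Z_i/Z_{i+1}$ admits the structure of an $H$-module. Any map $\bar H^{\wedge i}\to Z_i/Z_{i+1}$ therefore extends over $H\wedge\bar H^{\wedge i}$, and so vanishes on $\bar H^{\wedge(i+1)}$. By induction $\bar H^{\wedge i}\to\Sph\to Z$ lifts to $Z_i$ for every $i\le j+1$, which proves the claim.

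By \eqref{null} the map $NY\to NY\wedge S^\sigma\wedge\tau_{\le j}\Sph$ factors through $U$. So $az$ maps to zero in $\pi_{n,n-j}(NY\wedge\tau_{\le j}\Sph)$. The fiber of $NY\to NY\wedge\tau_{\le j}\Sph$ is $(j+1)$-connective, and hence $az=0$ by Lemma \ref{basic}(i).
\end{proof}

\begin{lemma}
\label{tower}
Let $n$ and $P$ be as in Proposition \ref{vanishing}. There is a tower $U^\bullet$ with $U^0=U$ such that
\begin{enumerate}
\item[(i)] $U^{6j+4}$ is $(j+2)$-connective, and
\item[(ii)] $a^P$ annihilates $E^w_{n,*}(U^\bullet)$ for $w\le6j+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define three filtrations and combine them by Lemma \ref{total}. The constructions with rings and modules are carried out in the category of $\mathcal T$-indexed diagrams, so they are functorial in $T$.

Let $R_T=NB_T$. Multiplication gives ring maps $R_T\to NH\to H$, natural in $T$. Let $I_T$ be the fiber of $R_T\to H$. It is a $1$-connective $R_T$-module, because $R_T$ is $0$-connective with $\pi_0R_T=\F$.

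The connective covers $\tau_{\ge i}Y_T$ form a filtered $B_T$-module. Its square, for the Day convolution of filtered spectra, is a filtered $R_T$-module in $C_2$-spectra, namely
\[
F_T^s=\colim_{i+i'\ge s}\ \tau_{\ge i}Y_T\wedge\tau_{\ge i'}Y_T .
\]
We have $F^0_T=NY_T$, and $F_T^s$ is $s$-connective.

Let $W^{p,s,l}$ be the limit over $\mathcal T$ of the diagram which has the value
\[
I_T^{\otimes l}\otimes_{R_T}F^s_T\quad\text{if }|T|>p,\qquad\text{and}\qquad 0\quad\text{if }|T|\le p.
\]
Then $W^{0,0,0}=U$, and $W^{p,s,l}=0$ for $p>j$. A diagram on $\mathcal T$ with a single nonzero value $V$, at $T$, has limit $\Sigma^{1-|T|}V$. Hence
\begin{equation}
\label{cubelayer}
W^{p,s,l}/W^{p+1,s,l}=\bigoplus_{|T|=p+1}\Sigma^{-p}\,I_T^{\otimes l}\otimes_{R_T}F^s_T .
\end{equation}
Let $U^\bullet$ be the tower associated with $W^{p,s,l}$ in Lemma \ref{total}.

By \eqref{cubelayer}, $W^{p,s,l}$ is $(s+l-j)$-connective. If $p\le j$ and $2p+2s+l\ge6j+4$, then $s+l\ge2j+2$. Thus $U^{6j+4}$ is a colimit of $(j+2)$-connective spectra, and (i) follows.

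To prove (ii) we examine the towers
\[
G^\bullet_{p,s}=\bigoplus_{|T|=p+1}\Sigma^{-p}\,I_T^{\otimes\bullet}\otimes_{R_T}(F_T^s/F_T^{s+1}).
\]
From here on $T$ is fixed, and no functoriality is required. Passing to the associated graded is symmetric monoidal, so
\[
\bigoplus_sF^s_T/F^{s+1}_T=N\Big(\bigoplus_i\tau_{\ge i}Y_T/\tau_{\ge i+1}Y_T\Big)
\]
as graded $R_T$-modules. Since $\pi_0B_T=\F$, a $B_T$-module with homotopy only in degree $i$ is a sum of copies of $\Sigma^iH$, with $B_T$ acting through the multiplication $B_T\to H$. The square of a sum is the sum of the squares and of induced cross terms. Hence $F^s_T/F^{s+1}_T$ is a sum of induced $R_T$-modules and, if $s=2i$, of copies of $S^{i+i\sigma}\wedge NH$.

An induced module remains induced when it is tensored with any other module. So by Lemma \ref{basic}(ii) the contribution of the induced summands to the second page is annihilated by $a$. The other summands of $G^\bullet_{p,2i}$ are copies of
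\begin{equation}
\label{summand}
\Sigma^{-p}S^{i+i\sigma}\wedge\big(I_T^{\otimes\bullet}\otimes_{R_T}NH\big).
\end{equation}
The tower in parentheses is the Adams tower of the ring map $NH\to H'$, where $H'=H\otimes_{R_T}NH$. The choice of an element of $T$ gives a ring map $NH\to R_T$ which is a section of $R_T\to NH$. These two maps induce maps of $NH$-algebras
\[
H=H\otimes_{NH}NH\to H\otimes_{R_T}NH\to H\otimes_{NH}NH=H .
\]
By Subsection \ref{towers}, the Adams towers of $NH\to H'$ and $NH\to H$ have the same second page. Using \eqref{shift}, we find that the group $E^l_{n,*}$ of \eqref{summand} is $E^l_{n+p-i,*}(I^{\otimes\bullet})$. By Proposition \ref{torsion} it is annihilated by $a^P$ unless $P$ divides
\[
t=n+p-i+l+1 .
\]
This group contributes to $E^w_{n,*}(U^\bullet)$ for $w=2p+4i+l$. If $w\le6j+3$, then $p+l\le6j+3$ and $i\le2j+1$. Thus $n-2j\le t\le n+6j+4$, and $P$ does not divide $t$. Now (ii) follows from Lemma \ref{total}.
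\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
It suffices to treat $L=(6j+4)P+1$. Let $z\in\pi_{n,n-j-L}(NY)$. By Lemmas \ref{push} and \ref{tower}(ii), the image of $a^{L-1}z$ in $\pi_{n,n-j-1}U$ lifts to $\pi_{n,n-j-1}U^{6j+4}$. This group is zero by Lemmas \ref{basic}(i) and \ref{tower}(i). Hence $a^Lz=0$ by Lemma \ref{detect}.
\end{proof}

\begin{remark}
The quadratic bound in Theorem \ref{main} arises here: the tower has about $6j$ stages, and each may cost a factor $a^P$ with $P$ of order $j$. If Proposition \ref{vanishing} held with $L$ of order $P$, the argument below would give savings of the conjectured order of magnitude in parts (a) and (b) of Theorem \ref{bounds}. We do not know whether it does.
\end{remark}

\section{Proofs of Theorems \ref{main}, \ref{bounds}, and \ref{regular}}
\label{proofs}
We now apply Proposition \ref{vanishing} to the double point class. If $X'$ is a finite complex of dimension at most $d$, then $Y=\Sigma^dDX'_+$ is $0$-connective, and by \eqref{shift}
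\begin{equation}
\label{translate}
\pi_{0,m}N(DX'_+)=\pi_{d,m-d}(NY).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Triangulate $X$ if it is a manifold. Put $J=100(j+1)^2$ and $m=2n-J$, and let $f\colon X\to\R^m$ be locally injective. By invariance of domain $m\ge n$, that is, $n\ge J$.

Let $P$ be the least power of two with $P\ge8j+6$. Then $P\le16j+10<n$. Choose $q$ with $1\le q\le P$ such that $d=n-q$ is congruent to $2j+1$ modulo $P$. The integers $d-2j,\dots,d+6j+4$ have residues $1,\dots,8j+5$, so none of them is divisible by $P$.

Put $m'=2d-j$. Since
\[
(6j+6)P+j+1\le(j+1)(96j+61)\le J,
\]
we have
\[
m'-m=J-2q-j\ge J-2P-j>(6j+4)P.
\]
Apply \eqref{translate} to $X'=X^{(d)}$. The class $a^{m'-m}\delta_d(f)$ lies in $\pi_{d,d-j}(NY)$, and it is zero by Proposition \ref{vanishing}, with $d$ in place of $n$. As $m'+2q=2n-j$, Proposition \ref{reduction} shows that $a^{2n-j}$ vanishes on $\tilde X$.

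The inequality $n\ge J$ gives $2(2n-j)\ge3(n+1)$, and in particular $2n\le2(2n-j)-3$. Lemma \ref{section}, applied to the deformation retract $K$ of $\tilde X$ and the empty subcomplex, yields an equivariant map $\tilde X\to S^{2n-j-1}$. By Theorem \ref{criteria}(i), $X$ embeds in $\R^{2n-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
Suppose that $M$ immerses in $\R^{2n-J}$, and put $j=\lfloor\frac1{10}\sqrt J\rfloor-1$. Then $M$ embeds in $\R^{2n-j}$, by Theorem \ref{main} if $j\ge0$ and by general position if $j=-1$. Part (a) is the case $J=\alpha(n)$, which is available by Cohen's theorem \cite{Coh}. Part (b) is the case $J=n-1$, and stably parallelizable manifolds immerse in $\R^{n+1}$ by \cite{Hir}.

The first assertion of (c) is Theorem \ref{main} with $j=\alpha(n)-1$. For the second we need $n>100\alpha(n)^2$. If $\alpha(n)\le14$ this follows from $n>19600$. If $\alpha(n)\ge15$ it follows from $n\ge2^{\alpha(n)}-1$.
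\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $f\colon M\to\R^{2n-J}$ be an immersion, and let $g$, $O$, $K$, and $K'$ be as in Subsection \ref{double}. Put $m=2n-j$, and let $i\colon\R^{2n-J}\to\R^m$ be the inclusion. Since $n\ge J>2j+3$, we have $2m\ge3(n+1)$ and $m\ge n+2$.

By \eqref{translate} with $X'=M$ and Proposition \ref{vanishing}, $a^{J-j}\delta(f)=0$. The spectrum $DO_+\simeq DM_+$ is $(-n)$-connective, so $\pi_{1,m}DO_+=0$ by Lemma \ref{basic}(i). Hence the first map in \eqref{cofiber} is injective on $\pi_{0,m}$, and
\[
\gamma(i\circ g|_K)=a^{J-j}\gamma(g|_K)=0 .
\]
By Lemma \ref{section}, $i\circ g|_{K'}$ extends to an equivariant map $K\to\R^m\setminus0$. By Theorem \ref{criteria}(i) the normalization of this extension is equivariantly homotopic to $\tilde f_1|_K$ for some embedding $f_1\colon M\to\R^m$.

Identify $K'$ with the unit tangent bundle of $M$. Letting the radius of $O$ tend to zero deforms $\tilde f_1|_{K'}$ to the normalized differential of $f_1$, and deforms the normalization of $i\circ g|_{K'}$ to the normalized differential of $i\circ f$. These differentials are therefore equivariantly homotopic. By Theorem \ref{criteria}(ii), $i\circ f$ is regularly homotopic to $f_1$.
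\end{proof}

\begin{remark}
Without a condition on $n$, no lower bound on $J$ in terms of $j$ gives the conclusion of Theorem \ref{regular}. Whitney's immersion $S^n\to\R^{2n}$ with one transverse double point is not regularly homotopic to an embedding, and its normal bundle is $TS^n$. If $n+1$ is divisible by a sufficiently high power of two, this bundle has $J$ independent sections. By \cite{Hir} the immersion is then regularly homotopic to an immersion into $\R^{2n-J}$. Theorem \ref{main} needs no condition on $n$ because it does not prescribe the regular homotopy class of the embedding.
\end{remark}

\end{document}
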